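\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{oq}{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
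\newcommand{\BCP}{\textsc{Bichromatic Closest Pair}}
\newcommand{\OV}{\textsc{Orthogonal Vectors}}

\title{Hardness of Approximate Nearest Neighbor Search\\
in Edit Distance up to Factor Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Bichromatic Closest Pair in edit distance is hard to
approximate within every factor below $3$. Assuming the Orthogonal Vectors
Conjecture, for all $\delta,\eps>0$, a $(3-\eps)$-approximation for $N$
binary strings of length $O(\log N)$ cannot be computed in
$O(N^{2-\delta})$ time. The earlier bound of Rubinstein (2018) was for a
factor that tends to $1$ with $\delta$, and $3$ is the triangle inequality
barrier identified in that work. With strings of length $N^{o(1)}$, the
same lower bound follows from much weaker assumptions: a strongly
subquadratic $(3-\eps)$-approximation would speed up Formula-SAT, and would
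solve the \emph{exact} problem in strongly subquadratic time. We also show
that $(3-\eps)$-approximating the edit distance of two $n$-bit strings
takes $n^{\Omega(1/\log\log n)}$ bits of communication.

Our reductions use interactive proofs in which the prover's messages are
secret-shared between Alice and Bob. Such a message can be simulated by a
cyclic shift of a periodic string, at almost no cost in edit distance.
\end{abstract}

\section{Introduction}

The input to \BCP{} consists of two lists $A,B$ of $N$ points in a metric
space. An $\alpha$-approximation is a pair in $A\times B$ whose distance is
at most $\alpha$ times the minimum. This is the offline form of Approximate
Nearest Neighbor search, and lower bounds for it carry over to data
structures.

Rubinstein \cite{Rub18} proved that for every $\delta>0$ there is an
$\eps=\eps(\delta)>0$ for which no $(1+\eps)$-approximation runs in
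$O(N^{2-\delta})$ time. His result covers Euclidean, Manhattan, Hamming and
edit distance, and assumes the Orthogonal Vectors Conjecture (OVC). In the
first three metrics the factor has to tend to $1$ with $\delta$, because
every fixed factor above $1$ is achievable in strongly subquadratic time
\cite{IM98,ACW16}. For edit distance the picture has been very different.
The best known factor in strongly subquadratic time, for strings of length
$L$, is $2^{O(\sqrt{\log L\log\log L})}$ \cite{OR07}. Yet, to our
knowledge, no lower bound excluded even a strongly subquadratic
$1.01$-approximation. Is some \emph{fixed} factor hard for every $\delta$?
Our main result is that every factor below $3$ is.

\begin{thm}\label{thm:intro-main}
Assuming OVC, for all constants $\delta,\eps>0$ there is a constant $C$
such that no $O(N^{2-\delta})$-time algorithm computes a
$(3-\eps)$-approximation to \BCP{} in edit distance on binary strings of
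length at most $C\log N$.
\end{thm}

The exponent $2$ and the logarithmic length are optimal. The factor $3$ is
the limit for reductions that encode each vector separately
(Section~\ref{sec:discussion}).

The usual justification for OVC was the Strong Exponential Time Hypothesis
(SETH). Refutations of SETH were announced in October 2026
\cite{Ope26eth,Cla26}, while OVC remains open (see \cite{Chu26}). This
makes it desirable to assume less. In the three normed metrics one cannot,
since the hardness statement of \cite{Rub18} is equivalent to OVC
\cite{CW19}. In edit distance, slightly longer strings allow much weaker
assumptions. The next theorem is unconditional.

\begin{thm}\label{thm:intro-weak}
Suppose that, for some constants $\delta,\eps\in(0,1)$, a
$(3-\eps)$-approximation to \BCP{} in edit distance on binary strings of
length $L$ can be computed in time $N^{2-\delta}\poly(L)$. Then the
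following can be solved in time $N^{2-\delta+o(1)}$:
\begin{enumerate}
\item[(a)] \OV{} in any dimension $d=N^{o(1/\log\log N)}$;
\item[(b)] given a Boolean formula $F$ of size at most
$2^{(\log N)^{0.49}}$ and two lists of $N$ assignments to the two halves
of its variables, deciding whether some pair satisfies $F$;
\item[(c)] \emph{exact} \BCP{} in edit distance on binary strings of
length $d\le 2^{(\log N)^{1/5}}$.
\end{enumerate}
The same conclusions follow from a $(2-\eps)$-approximation with this
running time for \emph{Monochromatic} Closest Pair, where there is a single
list and any two entries may be returned.
\end{thm}

By (b), such an algorithm would decide satisfiability of $n$-variable
formulas of size $2^{n^{0.48}}$ in time $2^{(1-\delta/2+o(1))n}$. We also
obtain a lower bound for data structures, and an unconditional one for
communication.

\begin{cor}\label{cor:ann}
Assuming OVC, for all constants $\delta,\eps,c>0$ there is a constant $C$
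such that no data structure for $N$ binary strings of length at most
$C\log N$ answers $(3-\eps)$-Approximate Nearest Neighbor queries in edit
distance with $O(N^c)$ preprocessing time and $O(N^{1-\delta})$ query time.
\end{cor}

\begin{cor}\label{cor:cc}
For every constant $\eps>0$, the randomized communication complexity of
approximating the edit distance of two $n$-bit strings within a factor
$3-\eps$ is $n^{\Omega(1/\log\log n)}$.
\end{cor}

\begin{rem}
We improve the edit distance case of Rubinstein's result. It is the only
one of his four cases in which a fixed factor or a weaker assumption is
possible. We prove nothing new for the other three, and we use the Hamming
case as the starting point for Theorem~\ref{thm:intro-main}.
Theorem~\ref{thm:intro-weak} and Corollary~\ref{cor:cc} do not depend on
it.
\end{rem}

\subsection{Techniques}

\subsubsection*{Interactive proofs and strings}

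Abboud and Rubinstein \cite{AR18} and Chen et al.\ \cite{CGLRR19} simulate
interactive proofs by the longest common subsequence (LCS). A random
challenge of Arthur becomes a concatenation. A message of Merlin becomes a
gadget in which an alignment selects one of several branches. This gives
large gaps in \emph{similarity}. It does not give a fixed gap in
\emph{distance}, because the unselected branches must be paid for in both
the yes and the no case.

\subsubsection*{Masking Merlin's messages}

We replace selection by rotation. Consider the strings
$(x_0x_1\cdots x_{p-1})^M$ and $(y_0y_1\cdots y_{p-1})^M$. For any
$s\in\Z_p$, deleting a $1/M$ fraction of each aligns $x_i$ with $y_{i+s}$
for all $i$. So Merlin can choose $s$ almost for free. The drawback is that
Alice learns only a uniformly random $i$, and Bob only $i+s$. They hold
additive shares of the message, and neither can read it.

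This is enough for the sum-check protocol, in which the verifier applies
only linear operations to the prover's messages until the last step. Its
soundness survives even if Merlin picks both shares. The lower bound on the
edit distance therefore does not have to show that good alignments are
rotations.

\subsubsection*{A gap of three}

At the end of the protocol the players hold short summaries $u,v$, and a
referee decides whether to accept. We remove the referee with more masked
rounds. Associate the vector $(1,u,v)$ over $\F_2$ with each accepted pair.
Merlin must write the players' own vector $(1,u,v)$ as a sum of such
vectors, and pays for each term. One term suffices if the pair is accepted.
Otherwise one term is impossible, and so are two, by parity. This is the
source of the factor $3$.

\subsection{Related work}

\paragraph{Closest pair.}
The closest earlier result is Theorem~1.2 of \cite{Rub18}, which builds on
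the Distributed PCP framework \cite{ARW17} and embeds Hamming distance into
edit distance. The isometric embedding of \cite{BDG25} shortens the strings
to $O(\log N)$ bits. No reduction that preserves Hamming distances can give
a fixed factor, as that problem is easy. Abboud and Ron-Zewi \cite{ARZ23}
sharpen the dependence of $\eps$ on $\delta$, and $\eps$ still tends to
$0$. For the monochromatic problem in $\ell_p$, Karthik and Manurangsi
\cite{KM20} rule out $(1+\eps(\delta))$-approximation in time
$N^{1.5-\delta}$. Parts (b) and (c) of Theorem~\ref{thm:intro-weak} are
modeled on the results of \cite{CGLRR19} for LCS similarity.

\paragraph{Edit distance.}
Cheap shifts are a known source of lower bounds for embeddings,
communication and queries \cite{KN06,AK10,AKO10}. Rotations of lists also
appear in the reduction of Abboud and Backurs \cite{AB17}. The metric
behind our referee gadget is a quotient of the cube by a linear code, of
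the kind studied by Khot and Naor \cite{KN06}. Separators between blocks
are standard (e.g.\ \cite{BI15}). The earlier communication lower bound for
constant-factor approximation that we know of is nearly logarithmic
\cite{AJP10}; unlike Corollary~\ref{cor:cc}, it applies to all constant
factors. Two recent preprints announce that the $\ell_1$ distortion of
\cite{OR07} is optimal up to the constant in the exponent \cite{Ope26l1},
and that the edit distance of a \emph{single} pair has an almost-linear
time approximation scheme \cite{Ope26ed}.

\paragraph{Interactive proofs.}
Our protocols adapt sum-check \cite{LFKN92} and the protocol of Goldwasser,
Kalai and Rothblum \cite{GKR15}. Interactive proofs of this kind were
brought to communication complexity in \cite{AW09}. That they can be
verified on secret-shared data is known in cryptography \cite{BBCGI19}.
Hiding Merlin's proof from both players also recalls zero-information
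protocols \cite{GPW16}. What is new here is the simulation of such
protocols by edit distance with a gap of $3$.

\subsection{Discussion and open problems}\label{sec:discussion}

\paragraph{Larger factors.}
Suppose that a reduction maps Alice's vector $a$ to a point $X_a$ and Bob's
vector $b$ to a point $Y_b$, with orthogonal pairs at distance at most $T$.
The path $X_a,Y_0,X_0,Y_b$ shows that \emph{every} pair is at distance at
most $3T$. This is the triangle inequality barrier discussed in
\cite{Rub18}. Likewise, the path $X_a,Y_0,X_{a'}$ limits the monochromatic
problem to a factor of $2$. Our results meet both barriers, but neither
barrier gives an algorithm.

\begin{oq}
Does \BCP{} in edit distance have a constant-factor approximation in time
$N^{2-\Omega(1)}\poly(L)$?
\end{oq}

\paragraph{Shorter strings.}
We encode Set Disjointness on $d$ elements by strings of length
$d^{O(\log\log d)}$. Polynomial length would extend
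Theorem~\ref{thm:intro-weak}(a) to all $d=N^{o(1)}$.

\begin{oq}
Does approximating the edit distance within some fixed factor above $1$
require $n^{\Omega(1)}$ bits of communication?
\end{oq}

\section{Preliminaries}

\subsection{Complexity assumptions}

In \OV{} we are given two lists of $N$ vectors in $\bits^d$, and must
decide whether some $a$ in the first and $b$ in the second have disjoint
supports.

\begin{conjecture}[OVC; see \cite{Wil05}]
For every $\delta>0$ there is a $c$ such that \OV{} in dimension $c\log N$
has no $O(N^{2-\delta})$-time algorithm.
\end{conjecture}

Our reductions are deterministic, and logarithms are to base $2$. We use
two known results in the proof of Theorem~\ref{thm:intro-main}.

\begin{thm}[{\cite[Theorem 4.1]{Rub18}}]\label{thm:rub}
Assuming OVC, for every $\delta>0$ there are $\eps_0,C_0>0$ such that no
$O(N^{2-\delta})$-time algorithm computes a $(1+\eps_0)$-approximation to
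\BCP{} in Hamming distance on $\bits^d$ with $d\le C_0\log N$.
\end{thm}

\begin{fact}[Expander samplers]\label{fact:sampler}
For all $\mu,\xi>0$ there is a $k$ with the following property. For every
perfect square $d$, one can construct in $\poly(d)$ time $k$-tuples
$I_1,\dots,I_d$ of elements of $[d]$ such that, for every
$\chi\in\bits^d$, the average of $\chi$ over $I_j$ differs from its average
over $[d]$ by less than $\mu/2$ for all but at most $\xi d$ values of $j$.
\end{fact}

To see this, take the neighborhoods in a power of the
Margulis--Gabber--Galil expander \cite[Section 8]{HLW06}. If the nontrivial
normalized eigenvalues are at most $\lambda$ in absolute value, the squared
deviations sum to at most $\lambda^2d$. So $\lambda^2\le\xi\mu^2/4$
suffices.

\subsection{Strings}

The edit distance $\ED(X,Y)$ is the least number of insertions, deletions
and substitutions that turn $X$ into $Y$. For strings of the same length
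$n$, let $\df(X,Y)=n-\LCS(X,Y)$. The symbols that an edit sequence leaves
untouched form a common subsequence, so $\ED(X,Y)\ge\df(X,Y)$. We view a
common subsequence as a non-crossing matching between equal symbols.

\begin{lem}[Separators]\label{lem:sep}
Let $x_1,\dots,x_K,y_1,\dots,y_K$ be strings of length $n$ that do not
contain the symbol $\#$. Suppose that $\df(x_i,y_j)\ge D$ for all $i,j$,
and let $\ell\ge 3D$. Then
\[
\df\bigl(x_1\#^\ell\cdots x_K\#^\ell,\;y_1\#^\ell\cdots y_K\#^\ell\bigr)
\ge KD .
\]
\end{lem}

\begin{proof}
Fix a non-crossing matching. We must find $2KD$ unmatched positions in the
two strings together. Form a bipartite graph on the $2K$ blocks, joining
$x_i$ to $y_j$ if some symbol of $x_i$ is matched into $y_j$. We assign at
least $vD$ unmatched positions to each component with $v$ vertices, and no
position to two components.

If $v=1$, the block has $n\ge D$ unmatched positions. If $v=2$, the two
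blocks have at least $2D$. Let $v\ge3$, and consider a block $z$ of degree
$g$ in the component. Each neighbor of $z$ except the last is followed by a
separator $\#^\ell$ that lies between two positions matched into $z$. Its
symbols could only be matched into $z$, so they are all unmatched. Assign
these $g-1$ separators to $z$. No separator is assigned to two blocks,
since that would force a crossing. The component has at least $v-1$ edges,
so it receives at least $2(v-1)-v\ge v/3$ separators. They contain at least
$vD$ positions.
\end{proof}

We will work over alphabets $\Gamma\times\bits$, so that a symbol has a
\emph{label} and a \emph{bit}. A \emph{flip} is a substitution that changes
only the bit. To \emph{tag} a string with $i$ is to replace each label
$\sigma$ by $(i,\sigma)$. We pass to the binary alphabet with a classical
non-overlapping code \cite{Gil60}, applied symbol by symbol.

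\begin{lem}[Binary encoding]\label{lem:binary}
Let $w=2\lceil\log|\Gamma|\rceil+5$. There is a code
$\phi:\Gamma\times\bits\to\bits^w$ such that a flip changes exactly one bit
of the codeword, and $\ED(\phi(X),\phi(Y))\ge\ED(X,Y)$ for all strings
$X,Y$.
\end{lem}

\begin{proof}
Write a symbol as $b_1\cdots b_m$, with $\lceil\log|\Gamma|\rceil$ bits for
the label followed by its own bit. Encode it as
$001\,b_11\,b_21\cdots b_m1$. A codeword ends with $1$ and contains $00$
only at its start. Hence two occurrences of codewords in a binary string
never overlap.

For any binary string $Z$, let $\psi(Z)$ list in order the symbols whose
codewords occur in $Z$. Then $\psi(\phi(X))=X$. If $Z=Z_1aZ_2$ with
$|a|\le1$, any two occurrences that lie neither in $Z_1$ nor in $Z_2$ would
overlap. So $\psi(Z)=\psi(Z_1)\,a'\,\psi(Z_2)$ with $|a'|\le1$. An edit of
$Z$ changes only the middle part $a$ of such a decomposition, and therefore
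changes $\psi(Z)$ by at most one edit. Apply this along a shortest edit
sequence from $\phi(X)$ to $\phi(Y)$.
\end{proof}

\section{Communication complexity}

\subsection{Masked protocols}

A \emph{schedule} is a sequence of $R$ rounds. Round $r$ has a size
$p_r\ge2$ and belongs to either Arthur or Merlin. A \emph{table} is a
function $f$ on $\Z_{p_1}\times\dots\times\Z_{p_R}$. Fixing its first
argument to $i$ gives a table $f_i$ on the remaining rounds.

Given a cost $c(u,v)$ for each pair of table entries, we define two values
of a pair of tables. If $R=0$, then $\lo(f,g)=\hi(f,g)=c(f,g)$. Otherwise,
according to the owner of the first round,
\begin{align*}
\text{Arthur:}&&\lo(f,g)&=\E_i\lo(f_i,g_i),
 &\hi(f,g)&=\E_i\hi(f_i,g_i),\\
\text{Merlin:}&&\lo(f,g)&=\min_{i,j}\lo(f_i,g_j),
 &\hi(f,g)&=\min_s\E_i\hi(f_i,g_{i+s}),
\end{align*}
where $i,j,s\in\Z_{p_1}$ and $i$ is uniform in the expectations. For
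bit-valued tables the cost is always $1$ for unequal bits and $0$ for equal
bits.

These are the values of a game. In each round Alice and Bob each record an
element, and at the end they look up their records in $f$ and $g$. In an
Arthur round they record the same random element. In a Merlin round, an
\emph{honest} Merlin chooses $s$, Alice records a uniformly random $i$, and
Bob records $j=i+s$. A \emph{cheating} Merlin chooses both $i$ and $j$.
Merlin knows the inputs and the past, and minimizes the expected cost. The
result is $\hi$ for the honest Merlin and $\lo$ for the cheating one.

A quantity is \emph{shared} if it is the sum of an element known to Alice
and an element known to Bob. In both games we call $s=(-i)+j$ the
\emph{message that Merlin sends}. It is shared. A linear combination of
shared quantities, with coefficients known to both players, is also shared.

\begin{defn}
A \emph{masked protocol} for a predicate $F(a,b)$ consists of a schedule,
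tables $u^a$ and $v^b$ whose entries are $k$-bit \emph{summaries}, and a
set $\Acc\subseteq\bits^k\times\bits^k$ of pairs that the \emph{referee}
accepts. The cost is $0$ on $\Acc$ and $1$ elsewhere. The protocol has
\emph{error} $\gamma$ if $\hi(u^a,v^b)=0$ whenever $F(a,b)=1$, and
$\lo(u^a,v^b)\ge1-\gamma$ whenever $F(a,b)=0$.
\end{defn}

In the protocols below, the referee runs in time $\poly(k)$. A table entry
can be computed in time polynomial in the round sizes and in the size of
the input and formula.

\subsection{Set Disjointness}

\begin{lem}\label{lem:ip}
Let $p$ be prime. Suppose that Alice holds $x\in\F_p^{2^r}$, Bob holds
$y\in\F_p^{2^r}$, and $t\in\F_p$ is shared. With $3r$ further rounds of
size $p$ and summaries of $2\lceil\log p\rceil$ bits, they can test the
claim $\ip xy=t$. If it is true, an honest Merlin can make the referee
always accept. If it is false, a cheating Merlin is accepted with
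probability at most $2r/p$.
\end{lem}

\begin{proof}
If $r=0$, each summary is the player's scalar and share of $t$, and the
referee checks the claim. Otherwise split the vectors into halves,
$x=(x_0,x_1)$ and $y=(y_0,y_1)$, and let
\[
q(X)=\ip{x_0+Xx_1}{y_0+Xy_1}=c_0+c_1X+c_2X^2 .
\]
Note that $c_0+c_2=\ip xy$. Merlin sends $\hat c_1$ and $\hat c_2$, which
define $\hat q(X)=(t-\hat c_2)+\hat c_1X+\hat c_2X^2$. Arthur then picks
$\rho\in\F_p$. The players recurse on $x_0+\rho x_1$, $y_0+\rho y_1$ and
$\hat q(\rho)$. The last quantity is shared, as it is linear in
$t,\hat c_1,\hat c_2$.

If the claim is true, Merlin sends $c_1,c_2$ and the new claim is true. If
it is false, then $\hat q\neq q$ whatever Merlin sends, so the new claim is
true with probability at most $2/p$.
\end{proof}

\begin{thm}\label{thm:disj}
Set Disjointness on $d$ elements has a masked protocol with error $\gamma$,
$O(\log d)$ rounds of size $p=O(\gamma^{-1}\log d)$, and summaries of
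$O(\log p)$ bits.
\end{thm}

\begin{proof}
Pad $d$ to $2^r$, index the coordinates by $i\in\bits^r$, and take a prime
$p\in[3r/\gamma,6r/\gamma]$. Arthur picks $\rho_1,\dots,\rho_r\in\F_p$.
Alice sets $x_i=a_i\prod_j\rho_j^{i_j}$ and Bob sets $y=b$. Then $\ip xy$
is a multilinear polynomial in $\rho$ with coefficients $a_ib_i$. It is
identically zero if the sets are disjoint. Otherwise it vanishes with
probability at most $r/p$. Apply Lemma~\ref{lem:ip} with $t=0$. The total
error is at most $3r/p$.
\end{proof}

\subsection{Formulas}

\begin{thm}\label{thm:formula}
Let $F(a,b)$ be computed by a complete binary tree of NAND gates of depth
$\Delta\ge2$, whose leaves are constants or literals of $a$ or $b$. Then
$F$ has a masked protocol with error $\gamma$, $O(\Delta^2)$ rounds of size
$p=O(\Delta^2/\gamma)$, and summaries of $O(\log p)$ bits.
\end{thm}

\begin{proof}
We run the protocol of \cite{GKR15} over a prime field $\F_p$ and postpone
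all its checks. Let $V_j:\F_p^j\to\F_p$ be the multilinear extension of the
values at depth $j$. Let $\eq(z,x)=\prod_i(z_ix_i+(1-z_i)(1-x_i))$. For
every $z\in\F_p^j$,
\[
V_j(z)=\sum_{x\in\bits^j}g_{j,z}(x),\qquad
g_{j,z}(x)=\eq(z,x)\bigl(1-V_{j+1}(x,0)V_{j+1}(x,1)\bigr),
\]
and $g_{j,z}$ has degree at most $3$ in each variable.

Stage $j=0,\dots,\Delta-1$ starts from a claim $V_j(z_j)=t_j$, where $z_0$
is empty and $t_0=1$.
\begin{enumerate}
\item For $i=1,\dots,j$, Merlin sends the coefficients of a polynomial
$q_i$ of degree at most $3$, and Arthur then picks $\rho_i$. The correct
polynomial is
$\sum_{x\in\bits^{j-i}}g_{j,z_j}(\rho_1,\dots,\rho_{i-1},X,x)$.
\item Merlin sends $y_0,y_1$, and Arthur then picks $\tau$. The correct
values are $V_{j+1}(\rho,0)$ and $V_{j+1}(\rho,1)$.
\item The next claim has $z_{j+1}=(\rho,\tau)$ and
$t_{j+1}=(1-\tau)y_0+\tau y_1$.
\end{enumerate}
Put $s_0=t_j$ and $s_i=q_i(\rho_i)$. The checks of stage $j$ are
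\[
q_i(0)+q_i(1)=s_{i-1}\quad(1\le i\le j),\qquad
s_j=\eq(z_j,\rho)(1-y_0y_1).
\]
There is also a final check $t_\Delta=V_\Delta(z_\Delta)$.

If $F(a,b)=1$, the correct messages pass all checks. Suppose that
$F(a,b)=0$ and all checks pass. The first claim is false and the last is
true. The checks force Merlin to answer a false claim with an incorrect
polynomial, or with an incorrect line $(1-X)y_0+Xy_1$. So some incorrect
polynomial or line agrees with the correct one at Arthur's next point.
There are at most $\Delta^2$ such points, so this has probability at most
$3\Delta^2/p$.

It remains to perform the checks on shares. The value $V_\Delta(z_\Delta)$
is shared, because it is a linear combination of the leaves, each of which
is known to one of the players. Let $\omega=\omega_A+\omega_B$ be the
shared vector consisting of this value and all of Merlin's messages. It has
dimension $O(\Delta^2)$. Each of the $O(\Delta^2)$ checks says that a
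polynomial of degree at most $2$ vanishes at $\omega$, and the coefficients
depend only on Arthur's choices. Arthur now picks a uniformly random linear
combination $Q$ of these polynomials. If some check fails, then
$Q(\omega)\ne0$ except with probability $1/p$. For a matrix $H$ determined
by $Q$,
\[
Q(\omega_A+\omega_B)=Q(\omega_A)+Q(\omega_B)-Q(0)+\ip{\omega_A}{H\omega_B}.
\]
Thus $Q(\omega)=0$ if and only if $\ip{\omega_A}{H\omega_B}$ equals the
shared value $(Q(0)-Q(\omega_A))-Q(\omega_B)$. Pad the vectors with zeros
and test this by Lemma~\ref{lem:ip}. The total error is $O(\Delta^2/p)$.
\end{proof}

\subsection{Removing the referee}

\begin{lem}\label{lem:referee}
Let $\Acc\subseteq\bits^k\times\bits^k$ and $\theta=4^{-k}/6$. There are
bit-valued tables $G^u$ and $H^v$, for $u,v\in\bits^k$, on a schedule that
depends only on $k$ and has $O(k^2)$ rounds of size at most $3$, such that
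\[
\lo(G^u,H^v)=\hi(G^u,H^v)=
\begin{cases}\theta&\text{if }(u,v)\in\Acc,\\
3\theta&\text{otherwise.}\end{cases}
\]
Moreover, $\lo(G^u,G^{u'})\ge2\theta$ and $\lo(H^u,H^{u'})\ge2\theta$ for
all $u\ne u'$.
\end{lem}

\begin{proof}
For $e\in\bits^{2k}$ define $h_e\in\F_2^{2k+1}$ by $h_e=(1,e)$ if
$e\in\Acc$, and $h_e=0$ otherwise. The two players follow the same rule,
and maintain shares of a vector $z\in\F_2^{2k+1}$. The initial share is
$(1,u,0)$ in table $G^u$ and $(0,0,v)$ in table $H^v$.

There are $2k$ phases. In each, Merlin sends $c\in\F_2^{2k+1}$, using
$2k+1$ rounds of size $2$, and Arthur then picks a bit. If the bit is $0$,
the new $z$ is $c$. If it is $1$, the new $z$ is $z+c$. Let
$e\in\bits^{2k}$ be the sequence of Arthur's bits.

Finally, Arthur picks $t\in\Z_3$ and then $y\in\F_2^{2k+1}$, bit by bit. If
$t\ne0$ and $\ip y{h_e}=1$, the players flip the first coordinate of $y$.
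So $y$ is uniform in $\F_2^{2k+1}$ if $t=0$, and uniform in $h_e^\perp$
otherwise. Each player outputs the inner product of $y$ with their own
share of $z$. The outputs differ when $\ip yz=1$, which has probability
$\lambda_e(z)/6$, where
\[
\lambda_e(z)=\begin{cases}0&\text{if }z=0,\\
1&\text{if }z=h_e\ne0,\\ 3&\text{otherwise.}\end{cases}
\]

Suppose that, at the start of a phase, $E$ is the set of strings $e$
consistent with Arthur's bits so far. We claim that both values of the
remaining game equal
\[
\frac1{6|E|}\min\Bigl\{\sum_{e\in E}\lambda_e(z_e):
\sum_{e\in E}z_e=z\Bigr\}.
\]
We have just shown this for $|E|=1$. For the inductive step, the values
after the phase depend on the shares of $c$ only through $c$, and either
kind of Merlin can choose any $c$. That choice is exactly a way of
splitting $z$ between the two halves of $E$.

Both values of the whole game are therefore $\theta\Lambda(z)$, where
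$\Lambda(z)$ is the minimum above for $E=\bits^{2k}$ and $z$ is the sum of
the initial shares. Always $\Lambda(z)\le3$. If $\Lambda(z)\le2$, then $z$
is a sum of $\Lambda(z)$ nonzero vectors $h_e$, each of which has first
coordinate $1$. For $z=(1,u,v)$ the number of terms must be odd, so
$\Lambda(z)$ is $1$ if $(u,v)\in\Acc$ and $3$ otherwise. For two distinct
tables of the same kind, $z$ is nonzero with first coordinate $0$, so
$\Lambda(z)\ge2$.
\end{proof}

\section{Approximate Closest Pair}

\subsection{From tables to strings}

\begin{lem}\label{lem:strings}
Fix a schedule with $R$ rounds, let $P=\prod_rp_r$, and let $M\ge1$ be an
integer. There are an integer $W\le PM^R$ and a map $S$ from bit-valued
tables to strings of a common length $n\le(3R+1)W$ such that, for all
$f,g$:
\begin{enumerate}
\item[(i)] $\df(S(f),S(g))\ge W\lo(f,g)$;
\item[(ii)] $S(f)$ can be turned into $S(g)$ by at most $W\hi(f,g)$ flips
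and at most $8R^2W/M$ insertions and deletions.
\end{enumerate}
The alphabet is $\Gamma\times\bits$, where $|\Gamma|\le(R+1)P$ and $\Gamma$
does not depend on $M$.
\end{lem}

\begin{proof}
We define $S_j$, $n_j$ and $W_j$ for tables on the last $j$ rounds, by
induction on $j$. Along with (i) and the bound on flips, we show that
$n_j\le(3j+1)W_j$ and that at most $2j(3j+1)W_j/M$ insertions and deletions
are used. For $j=R$ this is at most $8R^2W/M$.

For $j=0$, let $S_0(f)$ be the single symbol $(*,f)$, and let $n_0=W_0=1$.
For $j\ge1$, let $p$ be the size of the first of the $j$ rounds.

\emph{Arthur round.} Let $S_j(f)$ be the concatenation, over $i\in\Z_p$, of
$S_{j-1}(f_i)$ tagged with $i$. Put $W_j=pW_{j-1}$, and note that
$n_j=pn_{j-1}$. Pieces with different tags have no symbol in common, so
$\df$ is the sum of its values on corresponding pieces. This gives (i). For
(ii), edit each piece separately.

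\emph{Merlin round.} Let $\#$ be the symbol $(\#_j,0)$, where $\#_j$ is a
new label, and let $\ell=3W_{j-1}$. Define
\[
S_j(f)=\bigl(S_{j-1}(f_0)\,\#^\ell\,S_{j-1}(f_1)\,\#^\ell\cdots
S_{j-1}(f_{p-1})\,\#^\ell\bigr)^M,\qquad W_j=pMW_{j-1}.
\]
A block together with its separator has length
$n_{j-1}+\ell\le(3j+1)W_{j-1}$, so $n_j\le(3j+1)W_j$.

For (i), put $D=W_{j-1}\min_{i,i'}\lo(f_i,g_{i'})$, which is at most
$\ell/3$. By induction, every block of $S_j(f)$ and every block of $S_j(g)$
have $\df$ at least $D$. Lemma~\ref{lem:sep} gives
$\df(S_j(f),S_j(g))\ge pMD=W_j\lo(f,g)$.

For (ii), let $s\in\{0,\dots,p-1\}$ attain the minimum in $\hi(f,g)$.
Delete the last $s$ blocks of $S_j(f)$ and insert the first $s$ blocks of
$S_j(g)$ at the front, separators included. This takes at most
$2p(3j+1)W_{j-1}=2(3j+1)W_j/M$ operations. Each remaining block
$S_{j-1}(f_i)$ now faces a block $S_{j-1}(g_{i+s})$, and we edit it by
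induction. The number of flips is at most
$M\sum_iW_{j-1}\hi(f_i,g_{i+s})=W_j\hi(f,g)$. The total number of
insertions and deletions is at most
\[
\bigl(2(3j+1)+2(j-1)(3j-2)\bigr)W_j/M\le2j(3j+1)W_j/M .
\]

Finally, a label is one of $*,\#_1,\dots,\#_R$ together with the tags added
after it was introduced. So there are at most $(R+1)P$ labels.
\end{proof}

\begin{cor}\label{cor:embed}
For every schedule with $R\ge1$ rounds and every $\eta\in(0,1/2]$, there
are an integer $W$ and a map $\Phi$ from bit-valued tables to $\bits^L$,
with $L\le P\cdot(\eta^{-1}\log P)^{O(R)}$, such that
\[
\lo(f,g)\le\ED(\Phi(f),\Phi(g))/W\le\hi(f,g)+\eta .
\]
Given $f$, the string $\Phi(f)$ can be computed in time $\poly(L)$.
\end{cor}

\begin{proof}
Let $\Phi=\phi\circ S$, with $\phi$ and $w$ from Lemma~\ref{lem:binary} and
$M=\lceil8R^2w/\eta\rceil$. The lower bound follows from
Lemma~\ref{lem:binary}, the inequality $\ED\ge\df$, and (i). The upper
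bound follows from (ii), since after encoding a flip costs $1$ and an
insertion or deletion costs $w$. For the length, use $L=wn$,
$R\le\log P$ and $w=O(\log P)$.
\end{proof}

\subsection{Strings of logarithmic length}

Theorem~\ref{thm:intro-main} is proved by amplifying a small gap in Hamming
distance to a gap of almost $3$ in edit distance.

\begin{thm}\label{thm:amplify}
For all constants $\mu,\eps\in(0,1)$ and $C_1\ge1$ the following holds for
large $N$. Let $d$ be a perfect square with $\log N\le d\le C_1\log N$, and
let $0\le r\le d$. There are a threshold $T>0$ and maps $a\mapsto X_a$ and
$b\mapsto Y_b$ from $\bits^d$ to binary strings of length $O(d)$ such that
\begin{align*}
\|a-b\|_1\le r&\;\Longrightarrow\;\ED(X_a,Y_b)\le T,\\
\|a-b\|_1\ge r+\mu d&\;\Longrightarrow\;\ED(X_a,Y_b)>(3-\eps)T .
\end{align*}
After $N^{1/2+o(1)}$ preprocessing time, each string can be computed in
time $\poly(d)$.
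\end{thm}

\begin{proof}
Put $\xi=\eps/12$, and take $k$ and $I_1,\dots,I_d$ from
Fact~\ref{fact:sampler}. Let $\Acc$ consist of the pairs
$(u,v)\in\bits^k\times\bits^k$ with $\|u-v\|_1/k<r/d+\mu/2$. Write $u_j$
and $v_j$ for the restrictions of $a$ and $b$ to $I_j$. If
$\|a-b\|_1\le r$, then at least $(1-\xi)d$ of the pairs $(u_j,v_j)$ are
accepted. If $\|a-b\|_1\ge r+\mu d$, then at least $(1-\xi)d$ are rejected.

Apply Lemma~\ref{lem:referee} to $\Acc$, obtaining $\theta$ and a schedule
with $R$ rounds. Both depend only on the constant $k$. Put
$\zeta=\xi\theta/(3R+1)$, and let $\sigma_1\cdots\sigma_d$ be the string of
Claim~\ref{claim:sync} below. Let $\Gamma$ be the label set of
Lemma~\ref{lem:strings}. Let $w$ be the codeword length in
Lemma~\ref{lem:binary} for labels from $\Gamma$ tagged with letters of
$\sigma$. It is a constant that does not depend on $M$, so we may now set
$M=\lceil8R^2w/(\xi\theta)\rceil$. This fixes $S$ and the constants $W$
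and $n$.

Let $x_j=S(G^{u_j})$ and $y_j=S(H^{v_j})$. Let $X$ be the concatenation,
over $j\in[d]$, of $x_j$ tagged with $\sigma_j$, and define $Y$ likewise
from the $y_j$. The output strings are $X_a=\phi(X)$ and $Y_b=\phi(Y)$.
They have length $wnd=O(d)$.

Suppose that $\|a-b\|_1\le r$. Edit each $x_j$ into $y_j$ as in
Lemma~\ref{lem:strings}(ii). After encoding, the flips cost at most
$(1+2\xi)\theta Wd$, and the insertions and deletions at most
$\xi\theta Wd$. So $\ED(X_a,Y_b)\le T$, where $T=(1+3\xi)\theta Wd$.

Suppose that $\|a-b\|_1\ge r+\mu d$. In a non-crossing matching between $X$
and $Y$, list in order the pairs that join some $x_j$ to some $y_{j'}$ with
$j\ne j'$. Keep the first of them and every $n$-th one thereafter. Any two
kept pairs are at least $n$ positions apart in both strings, so they lie in
different blocks on both sides. Their indices $(j,j')$ thus form a
self-matching of $\sigma$, and there are at most $\zeta d$ of them. The
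list therefore has at most $n\zeta d\le\xi\theta Wd$ pairs. By
Lemma~\ref{lem:strings}(i),
\[
\ED(X_a,Y_b)\ge\df(X,Y)\ge\sum_j\df(x_j,y_j)-\xi\theta Wd
\ge(3-3\xi)\theta Wd .
\]
Since $(3-\eps)(1+3\xi)<3-3\xi$, this exceeds $(3-\eps)T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-main}]
We may assume that $\delta\le1/2$ and $\eps<1$. Take $\eps_0<1$ and $C_0$
from Theorem~\ref{thm:rub} for the exponent $2-\delta/2$, and consider a
Hamming instance whose optimum is $r^*$. Pad with zeros so that $d$ is a
perfect square and $\log N\le d\le C_1\log N$. Choose a constant
$\beta\in(0,1)$ so small that a Hamming ball of radius $\beta d$ has at
most $\sqrt N$ points. By searching these balls, in time $N^{3/2+o(1)}$, we
either solve the instance exactly or learn that $r^*>\beta d$.

In the latter case, apply Theorem~\ref{thm:amplify} with
$\mu=\eps_0\beta$ for each $r\in\{0,\dots,d\}$. The strings have length at
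most $C\log N$ for a constant $C$. Run a $(3-\eps)$-approximation algorithm
on each of the $d+1$ instances. Among the pairs returned, output the
closest in Hamming distance. For $r=r^*$ the returned pair has edit
distance at most $(3-\eps)T$, so its Hamming distance is less than
$r^*+\mu d\le(1+\eps_0)r^*$. If the algorithm takes time
$O(N^{2-\delta})$, the total time is $O(N^{2-\delta/2})$. This contradicts
Theorem~\ref{thm:rub}.
\end{proof}

\subsubsection{Strings with few self-matches}

A \emph{self-matching} of $\sigma$ is a sequence of pairs $(j,j')$,
strictly increasing in both coordinates, with $j\ne j'$ and
$\sigma_j=\sigma_{j'}$. Strings without long self-matchings are due to
Haeupler and Shahrasbi \cite{HS17}, and are used for a similar purpose in
\cite{BDG25}. We include a proof of the version we need.

\begin{claim}\label{claim:sync}
Let $\zeta>0$ and $C_1$ be constants, and let $\log N\le d\le C_1\log N$.
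In time $N^{1/2+o(1)}$ one can find a string of length $d$, over an
alphabet of constant size, whose self-matchings have at most $\zeta d$
pairs.
\end{claim}

\begin{proof}
Fix an integer $K>4^{2/\zeta}$, let $m=\lfloor\log N/(2\log K)\rfloor$, and
consider a random string in $[K]^m$. There are at most $4^m$ increasing
sequences of pairs $(j,j')$ with $j\ne j'$. The pairs of such a sequence
are the edges of disjoint paths, since an increasing partial map without
fixed points has no cycles. So a sequence of $t$ pairs is a self-matching
with probability $K^{-t}$. As $4^mK^{-\zeta m/2}<1$, some string has no
self-matching with more than $\zeta m/2$ pairs. Find one by testing all
$K^m\le\sqrt N$ strings with dynamic programming. Concatenate
$\lceil d/m\rceil=O(1)$ copies of it over disjoint alphabets, and truncate
to length $d$. A self-matching of the result has at most
$\lceil d/m\rceil\zeta m/2\le\zeta d$ pairs.
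\end{proof}

\subsection{Weaker assumptions}

\begin{thm}\label{thm:general}
Let $\eps\in(0,1)$. Suppose that $F$ has a masked protocol with error
$\eps/8$, $R$ rounds of size at most $p$, and $k$-bit summaries. Then there
are a threshold $T>0$ and maps $a\mapsto X_a$ and $b\mapsto Y_b$ into
$\bits^L$, with
\[
\log L=O\bigl((R+k^2)(k+\log(pR/\eps))\bigr),
\]
such that $\ED(X_a,Y_b)\le T$ if $F(a,b)=1$, and $\ED(X_a,Y_b)>(3-\eps)T$
if $F(a,b)=0$. Given the tables and $\Acc$, each string can be computed in
time $\poly(L)$.
\end{thm}

\begin{proof}
Put $\gamma=\eps/8$. Append the schedule of Lemma~\ref{lem:referee} to that
of the protocol. Let Alice continue with $G^u$ when her summary is $u$, and
Bob with $H^v$ when his is $v$. This gives bit-valued tables $f^a$ and
$g^b$. The effect is to replace the referee's cost $c\in\bits$ by
$\theta(1+2c)$, and both values commute with increasing affine maps. Hence
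$\hi(f^a,g^b)=\theta$ if $F(a,b)=1$, and
$\lo(f^a,g^b)\ge(3-2\gamma)\theta$ otherwise.

Apply Corollary~\ref{cor:embed} with $\eta=\gamma\theta$. Let
$X_a=\Phi(f^a)$, $Y_b=\Phi(g^b)$ and $T=(1+\gamma)\theta W$. The gap
follows from $(3-\eps)(1+\gamma)<3-2\gamma$. The length bound holds because
the schedule has $R+O(k^2)$ rounds, $\log P=O(R\log p+k^2)$, and
$\log(1/\eta)=O(k+\log(1/\eps))$.
\end{proof}

For constant $\eps$, Theorems~\ref{thm:disj} and~\ref{thm:formula} now give
\begin{equation}\label{eq:lengths}
L=d^{O(\log\log d)}\ \text{ for Set Disjointness,}\qquad
L=2^{O(\Delta^2\log\Delta)}\ \text{ for depth-$\Delta$ formulas.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:intro-weak}]
Encode both lists by Theorem~\ref{thm:general} and run the approximation
algorithm. If any pair satisfies $F$, then so does the pair returned. It
therefore suffices to check that $L=N^{o(1)}$ in each case.

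For (a), this is immediate from \eqref{eq:lengths}. For (b), a formula of
size $s$ can be balanced to depth $O(\log s)$ in polynomial time
\cite{Spi71}. It can then be rewritten as a complete NAND tree of depth
$\Delta=O((\log N)^{0.49})$, and $\Delta^2\log\Delta=o(\log N)$.

For (c), fix $t\le d$. Whether $\ED(a,b)\le t$ is a reachability question
in the dynamic programming graph. Its $O(d^3)$ vertices record two
positions and the cost so far, and the presence of each edge depends on at
most one test $a_i=b_j$. Repeated squaring gives a formula of depth
$O(\log^2d)=O((\log N)^{0.4})$, constructible in time $N^{o(1)}$. Solve the
resulting instance of (b) for each $t$, and output the pair found for the
least feasible $t$.

\emph{The monochromatic problem.} We modify the protocol so that points of
the same color are far apart. Put $\gamma=\eps/8$. Number the $2N$ inputs
with $m=\lceil\log2N\rceil$ bits each, and take a prime
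$q\in[m/\gamma,2m/\gamma]$. Add an initial Arthur round that picks
$\rho\in\F_q$. Each player appends to the summary the value at $\rho$ of
the polynomial whose coefficients are the bits of the input's number. The
referee ignores these values.

Now play the tables of two different inputs of the same color against each
other. With probability at least $1-\gamma$ over $\rho$, their summaries
differ whatever happens later. By the last part of Lemma~\ref{lem:referee},
the corresponding bit-valued tables have $\lo\ge2\theta(1-\gamma)$. So, in
the construction of Theorem~\ref{thm:general}, their strings are at
distance at least $(2-2\gamma)\theta W>(2-\eps)T$. A
$(2-\eps)$-approximation on the union of the two lists must then return a
bichromatic pair satisfying $F$, if there is one.

The modified protocol has $k+\log(pR)=O(\log\log N)$. Hence
$\log L=O\bigl(R\log\log N+(\log\log N)^3\bigr)$. This is $o(\log N)$ in
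all three cases, since $R=O(\log d)$ in (a) and $R=O((\log N)^{0.98})$ in
(b) and (c).
\end{proof}

\subsection{Approximate Nearest Neighbor and communication}

The passage to data structures is the standard partitioning argument, as in
\cite{Rub18}.

\begin{proof}[Proof of Corollary~\ref{cor:ann}]
We may assume that $c\ge1$ and $\delta\le1$. Put $\nu=1/(2c)$. Let $C'$ be
the constant of Theorem~\ref{thm:intro-main} for the exponent
$2-\nu\delta/2$, and let $C=C'/\nu$. Given a \BCP{} instance with strings
of length at most $C'\log N=C\log(N^\nu)$, divide $A$ into $N^{1-\nu}$
groups of size $N^\nu$. Building a data structure for every group takes
time $O(N^{3/2})$. Query every structure with every $b\in B$, compute the
distance of each answer, and keep the best pair. This gives a
$(3-\eps)$-approximation in time $N^{2-\nu\delta}\poly(\log N)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
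By \eqref{eq:lengths}, for some $d=n^{\Omega(1/\log\log n)}$ Alice and Bob
can encode an instance of Set Disjointness on $d$ elements by strings of a
common length at most $n$, without communicating. Appending the same suffix
to both brings the length to $n$ and preserves the edit distance. A
$(3-\eps)$-approximation then decides disjointness, which takes $\Omega(d)$
bits of randomized communication \cite{KS92}.
\end{proof}

\begin{thebibliography}{CGLRR19}
\small

\bibitem[AB17]{AB17} A.~Abboud and A.~Backurs. Towards hardness of
approximation for polynomial time problems. ITCS 2017.

\bibitem[ACW16]{ACW16} J.~Alman, T.~M. Chan, and R.~Williams. Polynomial
representations of threshold functions and algorithmic applications. FOCS
2016.

\bibitem[AJP10]{AJP10} A.~Andoni, T.~S. Jayram, and M.~P\u{a}tra\c{s}cu.
Lower bounds for edit distance and product metrics via Poincar\'e-type
inequalities. SODA 2010.

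\bibitem[AK10]{AK10} A.~Andoni and R.~Krauthgamer. The computational
hardness of estimating edit distance. \emph{SIAM J. Comput.} 39(6), 2010.

\bibitem[AKO10]{AKO10} A.~Andoni, R.~Krauthgamer, and K.~Onak.
Polylogarithmic approximation for edit distance and the asymmetric query
complexity. FOCS 2010.

\bibitem[AR18]{AR18} A.~Abboud and A.~Rubinstein. Fast and deterministic
constant factor approximation algorithms for LCS imply new circuit lower
bounds. ITCS 2018.

\bibitem[ARW17]{ARW17} A.~Abboud, A.~Rubinstein, and R.~Williams.
Distributed PCP theorems for hardness of approximation in P. FOCS 2017.

\bibitem[ARZ23]{ARZ23} E.~Abboud and N.~Ron-Zewi. Finer-grained reductions
in fine-grained hardness of approximation. arXiv:2311.00798.

\bibitem[AW09]{AW09} S.~Aaronson and A.~Wigderson. Algebrization: a new
barrier in complexity theory. \emph{ACM Trans. Comput. Theory} 1(1), 2009.

\bibitem[BBC+19]{BBCGI19} D.~Boneh, E.~Boyle, H.~Corrigan-Gibbs, N.~Gilboa,
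and Y.~Ishai. Zero-knowledge proofs on secret-shared data via fully linear
PCPs. CRYPTO 2019.

\bibitem[BDG+25]{BDG25} S.~Bhattacharya, S.~Dey, E.~Goldenberg, M.~Habib,
B.~Haeupler, Karthik C.~S., and M.~Kouck\'y. Constant rate isometric
embeddings of Hamming metric into edit metric. arXiv:2504.03605.

\bibitem[BI15]{BI15} A.~Backurs and P.~Indyk. Edit distance cannot be
computed in strongly subquadratic time (unless SETH is false). STOC 2015.

\bibitem[CGL+19]{CGLRR19} L.~Chen, S.~Goldwasser, K.~Lyu, G.~N. Rothblum,
and A.~Rubinstein. Fine-grained complexity meets IP = PSPACE. SODA 2019.

\bibitem[Chu26]{Chu26} N.~Chukhin. Exhaustive search is hard to beat in
constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231.

\bibitem[Cla26]{Cla26} Claude (Anthropic). Manuscript announcing
subexponential algorithms for $k$-SAT, October 2026. Cited after
\cite{Chu26}.

\bibitem[CW19]{CW19} L.~Chen and R.~Williams. An equivalence class for
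orthogonal vectors. SODA 2019.

\bibitem[Gil60]{Gil60} E.~N. Gilbert. Synchronization of binary messages.
\emph{IRE Trans. Inform. Theory} 6(4), 1960.

\bibitem[GKR15]{GKR15} S.~Goldwasser, Y.~T. Kalai, and G.~N. Rothblum.
Delegating computation: interactive proofs for muggles. \emph{J. ACM}
62(4), 2015.

\bibitem[GPW16]{GPW16} M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Zero-information protocols and unambiguity in Arthur--Merlin communication.
\emph{Algorithmica} 76(3), 2016.

\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander
graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43(4), 2006.

\bibitem[HS17]{HS17} B.~Haeupler and A.~Shahrasbi. Synchronization strings:
codes for insertions and deletions approaching the Singleton bound. STOC
2017.

\bibitem[IM98]{IM98} P.~Indyk and R.~Motwani. Approximate nearest
neighbors: towards removing the curse of dimensionality. STOC 1998.

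\bibitem[KM20]{KM20} Karthik C.~S. and P.~Manurangsi. On closest pair in
Euclidean metric: monochromatic is as hard as bichromatic.
\emph{Combinatorica} 40(4), 2020.

\bibitem[KN06]{KN06} S.~Khot and A.~Naor. Nonembeddability theorems via
Fourier analysis. \emph{Math. Ann.} 334, 2006.

\bibitem[KS92]{KS92} B.~Kalyanasundaram and G.~Schnitger. The probabilistic
communication complexity of set intersection. \emph{SIAM J. Discrete Math.}
5(4), 1992.

\bibitem[LFKN92]{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan.
Algebraic methods for interactive proof systems. \emph{J. ACM} 39(4), 1992.

\bibitem[Ope26a]{Ope26ed} OpenAI. An almost-linear approximation scheme for
edit distance. Preprint, September 2026.

\bibitem[Ope26b]{Ope26l1} OpenAI. Edit distance in $\ell_1$: matching
bounds up to constants in the exponent. Preprint, September 2026.

\bibitem[Ope26c]{Ope26eth} OpenAI. The Exponential Time Hypothesis is
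false. Preprint, October 2026. Cited after \cite{Chu26}.

\bibitem[OR07]{OR07} R.~Ostrovsky and Y.~Rabani. Low distortion embeddings
for edit distance. \emph{J. ACM} 54(5), 2007.

\bibitem[Rub18]{Rub18} A.~Rubinstein. Hardness of approximate nearest
neighbor search. STOC 2018; arXiv:1803.00904.

\bibitem[Spi71]{Spi71} P.~M. Spira. On time-hardware complexity tradeoffs
for Boolean functions. Fourth Hawaii International Conference on System
Sciences, 1971.

\bibitem[Wil05]{Wil05} R.~Williams. A new algorithm for optimal
2-constraint satisfaction and its implications. \emph{Theoret. Comput.
Sci.} 348(2--3), 2005.

\end{thebibliography}

\end{document}
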